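\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcounter{paraga}[section]
\newcommand{\paraga}{\medskip\addtocounter{paraga}{1}\noindent{\bf\arabic{paraga}.}\ }
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\K{\mathcal K}
\def\eps{\varepsilon}
\def\re{\mathrm{Re}\,}
\def\im{\mathrm{Im}\,}
\def\ad{\mathrm{ad}}

\title{\textbf{Optimal exponential stability for near-integrable quasi-convex Hamiltonians}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor in the exponential, the shortest time in which the actions of an $\alpha$-Gevrey perturbation of a quasi-convex integrable Hamiltonian can move by a distance $\rho$. We treat all $\alpha\geq1$, all $n\geq3$ and all $\rho$ between $C\sqrt\eps$ and $1$. In particular, a drift of order one takes a time at least $\exp(c\eps^{-1/(2\alpha(n-2))})$, and up to the time $\exp(c\eps^{-1/(2\alpha(n-1))})$ the actions move by $O(\eps^{1/(n-1)})$ only.
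\end{abstract}

\section{Introduction}

We study how fast the action variables can move in a Hamiltonian system
\[ H(\theta,I)=h(I)+f(\theta,I),\qquad (\theta,I)\in\T^n\times\R^n,\qquad |f|\leq\eps\ll1 . \]
For $n\geq3$, Arnold \cite{Arn64} showed that they may drift by an amount independent of $\eps$. For analytic $H$ and steep $h$, Nekhoroshev \cite{Nek77} showed that such a drift is exponentially slow: all solutions satisfy
\[ |I(t)-I(0)|\leq C\eps^b,\qquad |t|\leq\exp(c\eps^{-a}). \]
One expects a larger $a$ to be available at the price of a smaller $b$. Our purpose is to find all the admissible pairs $(a,b)$ when $h$ is quasi-convex.

In this case Lochak and Neishtadt \cite{Loc92,LN92} and P\"oschel \cite{Pos93} obtained $a=b=1/(2n)$. Marco and Sauzin \cite{MS02} extended this to $\alpha$-Gevrey systems, with $a=1/(2\alpha n)$; the analytic case is $\alpha=1$. Bounemoura and Marco \cite{BM11} observed that a drifting orbit has to cross a simple resonance, where stability is better. They deduced
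\[ a=\frac{1-2b}{2(n-1)},\qquad 0\leq b\leq\frac1{2n}, \]
in the analytic case, and reached $a=1/(2\alpha(n-1))$ for $b=0$ in the Gevrey case. Here $b=0$ stands for a small fixed radius. They expected this time scale to be optimal. For analytic systems it is not: J.~Zhang and K.~Zhang \cite{ZZ17} proved that a fast orbit also has to approach a double resonance, and obtained
\[ a=\frac{1-8b}{2(n-2)},\qquad 0<b<\frac1{2n+4}. \]

In the other direction, there are orbits with a drift of order one in a time $\exp(C\eps^{-1/(2\alpha(n-2))})$. They are due to Bessi \cite{Bes96,Bes97} and K.~Zhang \cite{Zha11} for $\alpha=1$ (see also \cite{LM05}), and to Marco and Sauzin \cite{MS02} for $\alpha>1$.

To our knowledge, three questions remained open. The exponent $1/(2(n-2))$ was approached but not attained. In the Gevrey case there was still a gap between $1/(2\alpha(n-1))$ and $1/(2\alpha(n-2))$, as pointed out in \cite{BF17}. Finally, the best $a$ was not known for any $0<b<1/2$. We shall prove that the best exponent is given by
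\begin{equation}\label{ab}
\alpha\,a(b)=\begin{cases}
\dfrac{1-2b}{2(n-2)} & \text{if } 0\leq b\leq\frac1{2(n-1)},\\[3mm]
\dfrac1{2(n-1)} & \text{if } \frac1{2(n-1)}\leq b\leq\frac1{n-1},\\[3mm]
\dfrac{1-2b}{2(n-3)} & \text{if } \frac1{n-1}<b\leq\frac12,
\end{cases}
\end{equation}
and that it is attained.

\section{Main results}

\paraga Let $n\geq3$, $\T=\R/2\pi\Z$ and $\mathcal D=\T^n\times B(0,R)$. All vectors, including integer ones, are measured in the Euclidean norm. For $\alpha\geq1$ and $L>0$ we use the Gevrey norm of \cite{MS02,BM11},
\[ |u|_{\alpha,L}=\sum_{l}L^{|l|\alpha}(l!)^{-\alpha}\sup_{\mathcal D}|\partial^lu| . \]
It is an algebra norm. A bounded holomorphic function on a complex neighbourhood of width $s$ has a finite $(1,L)$-norm for $L<s$, so the analytic case is included. We consider systems satisfying
\begin{equation}\label{C}\tag{$C$}
\begin{cases}
H=h+f,\quad |h|_{\alpha,L}\leq M,\quad |f|_{\alpha,L}\leq\eps,\\
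|\nabla h(I)|\geq m,\quad \nabla^2h(I)v\cdot v\geq m|v|^2\ \text{ for } v\perp\nabla h(I).
\end{cases}
\end{equation}
As in \cite{BM11}, a positive constant is called \emph{stable} if it depends only on the parameters, here $n,\alpha,L,R,m,M$. For $0<\sqrt\eps\leq\rho\leq1$ we set
\begin{equation}\label{defK}
\K(\eps,\rho)=\min\Big\{\Big(\frac\rho{\sqrt\eps}\Big)^{\frac1{n-3}},\ \max\Big\{\eps^{-\frac1{2(n-1)}},\Big(\frac\rho{\sqrt\eps}\Big)^{\frac1{n-2}}\Big\}\Big\},
\end{equation}
the first term being omitted if $n=3$. Then $\K(\eps,\eps^b)=\eps^{-\alpha a(b)}$, with $a(b)$ as in (\ref{ab}). Moreover $\K\geq1$, and $\K$ changes by a bounded factor when $\eps$ and $\rho$ do.

\paraga Our first result is the stability estimate.

\begin{theorem}\label{stab}
There are stable constants $c_1,c_2,c_3$ such that, if $H$ satisfies (\ref{C}) and $c_1\sqrt\eps\leq\rho\leq\min(1,R/2)$, every solution with $I(0)\in B(0,R/2)$ satisfies
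\[ |I(t)-I(0)|\leq\rho,\qquad |t|\leq c_2\,\eps^{-1/2}\exp\big(c_3\K(\eps,\rho)^{1/\alpha}\big). \]
\end{theorem}

A fixed $\rho$ gives the exponent $a=1/(2\alpha(n-2))$, with no loss. The choice $\rho=c_1\eps^{1/(n-1)}$ gives
\[ a=\frac1{2\alpha(n-1)},\qquad b=\frac1{n-1}, \]
which improves both classical exponents at once. For $n=3$, this says that all orbits stay within $O(\sqrt\eps)$ of their initial action up to the time $\exp(c\eps^{-1/(4\alpha)})$.

\paraga Our second result shows that Theorem~\ref{stab} is optimal in its whole range.

\begin{theorem}\label{instab}
Let $h(I)=I_n+\frac12|I|^2$ and $R=1/2$. There are $c_4,c_5>0$, depending only on $n,\alpha,L$, with the following property. If $0<\sqrt\eps\leq\rho\leq c_4$, there exist $f=f(\theta)$ with $|f|_{\alpha,L}\leq\eps$, a solution of $h+f$ with $I(0)\in B(0,R/2)$, and a time $t$ such that
\[ |I(t)-I(0)|>\rho,\qquad 0<t\leq\eps^{-1/2}\exp\big(c_5\K(\eps,\rho)^{1/\alpha}\big). \]
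\end{theorem}

Optimality is meant in the usual sense: the estimate cannot be improved in the class (\ref{C}). We do not claim that such orbits exist for every $h$, and we do not try to match $c_3$ with $c_5$.

\paraga Here is an informal explanation of (\ref{defK}). On the time scale $\exp(K^{1/\alpha})$, the only harmonics which matter at the frequency $\omega$ are those with $|k|\lesssim K$ and $|k\cdot\omega|\lesssim K\sqrt\eps$. Suppose that they span $\R^n$ all along the orbit. A fast orbit follows a resonance of bounded order, and the determinant of $n$ independent harmonics, one of which is bounded, gives $K^{n-1}\sqrt\eps\gtrsim1$. The orbit also crosses a resonance of order about $1/\rho$, which gives $K^{n-2}\sqrt\eps\gtrsim\rho$. If the harmonics do not span, the orbit is trapped near a periodic frequency. It may still move around this frequency, with one degree of freedom less, and this requires $K^{n-3}\sqrt\eps\gtrsim\rho$.

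The trapping argument is Lochak's \cite{Loc92}, and the crossing argument comes from \cite{BM11}. The idea of averaging before applying a stability estimate is taken from \cite{ZZ17} and goes back to \cite{MG95}. We add two ingredients. One is a lattice attached to the whole orbit, which records all its traps. The other is an induction on shorter and shorter pieces of the orbit, in which the order of each resonance is paid for by a decrease of the perturbation. Theorem~\ref{instab} uses Arnold's model and Bessi's variational method, along a path of frequencies with suitable arithmetic properties, as in \cite{Zha11}.

\paraga The letters $C,c$ denote stable constants which may change from line to line. We use three classical facts on the successive minima $\lambda_1\leq\dots\leq\lambda_d$ of a lattice $\mathcal L$ in a normed space of dimension $d$ (see \cite{Cas}).
\begin{itemize}
\item Every point is within $d\lambda_d$ of $\mathcal L$.
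\item (Minkowski) $\lambda_1\cdots\lambda_d\,\mathrm{vol}(\text{unit ball})\leq2^d\,\mathrm{covol}(\mathcal L)$.
\item (Mahler) $\lambda_1(\mathcal L)\lambda_d(\mathcal L^*)\leq d!$, where the dual lattice $\mathcal L^*$ carries the dual norm.
\end{itemize}

\section{Averaging}

\paraga We treat all $\alpha\geq1$ together by writing Gevrey functions as sums of analytic ones, in the spirit of \cite{Pop04,BMM}. For $D\subset\R^n$, let $D_r$ be its open $r$-neighbourhood in $\R^n$, and let
\[ W(D,r,s)=\{(\theta,I)\ |\ \re I\in D_r,\ |\im\theta|<s,\ |\im I|<rs\}. \]
A function $f$ on $\T^n\times D_r$ has \emph{type} $(D,r,\ell,\mu)$ if $f=\sum_{i\geq1}f^i$, where $f^i$ is real on real points, and is holomorphic and bounded by $\mu e^{-i}$ on $W(D,r,\ell i^{1-\alpha})$. A Hamiltonian $h+f$ has this type if $f$ does and if, moreover, $h$ is holomorphic with $|\nabla^2h|\leq\kappa$ on $\{\re I\in D_r,\ |\im I|<r\}$ and $\nabla^2h\geq\kappa^{-1}$ on $D_r$. The constant $\kappa$ is fixed by the next lemma. The type is inherited by $(D',r',\ell',\mu')$ when $D'_{r'}\subset D_r$, $r'\leq r$, $\ell'\leq\ell$ and $\mu'\geq\mu$.

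\begin{lemma}\label{reduc}
There are stable constants $\kappa\geq2$, $\rho_0$, $\ell_*$ such that the following holds for $\eps$ small enough. Consider a solution of (\ref{C}) with $I(0)\in B(0,R/2)$, and let $\mathcal B=\overline B(I(0),\rho_0)$. As long as $I(t)\in\mathcal B$, it is also a solution of a Hamiltonian $H_0=h_0+f_0$ of type $(\mathcal B,\eps^{1/4},\ell_*,C\eps)$. The bounds on $\nabla^2h_0$ hold with $\kappa/2$ in place of $\kappa$, and $|\nabla h_0|\geq m/2$ on $\mathcal B$.
\end{lemma}

\begin{proof}
Let $E$ be the energy of the solution. It is also a solution of $H+\lambda(H-E)^2=\tilde h+\tilde f$, where $\tilde h=h+\lambda(h-E)^2$ and $|\tilde f|_{\alpha,L}\leq C\eps$. We have
\[ \nabla^2\tilde h=(1+2\lambda(h-E))\nabla^2h+2\lambda\,\nabla h\otimes\nabla h . \]
We choose $\lambda$ large and then $\rho_0$ small. Then $\nabla^2\tilde h\geq m/4$ and $|\nabla\tilde h|\geq3m/4$ on $B(I(0),4\rho_0)\subset B(0,R)$.

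Let $u$ be $\tilde h$ or $\tilde f$. We claim that $u=\sum u^i$ over $B(I(0),3\rho_0)$, with $|u^i|\leq C|u|_{\alpha,L}e^{-2i}$ for $|\im\theta|,|\im I|<\ell_*i^{1-\alpha}$. For $\alpha=1$ take $u^1=u$. For $\alpha>1$, multiply $u$ by a Gevrey cut-off in $I$ and regard the product as a function on $\T^{2n}$. Its Fourier coefficients are bounded by $C|u|_{\alpha,L}e^{-4\gamma|k|^{1/\alpha}}$, with $\gamma$ stable. Let $u^i$ collect the harmonics with $i-1\leq\gamma|k|^{1/\alpha}<i$. There are at most $Ci^{2n\alpha}$ of them, and each grows by a factor at most $e^i$ on the strip if $\ell_*$ is small. This proves the claim.

Put $p=\lceil\log(1/\eps)\rceil$, $h_0=\sum_{i\leq p}\tilde h^i$ and $f_0=\tilde f+\sum_{i>p}\tilde h^i$. For $i>p$ we have $e^{-2i}\leq\eps e^{-i}$, so $f_0$ has the required type. By Cauchy's estimates, $\nabla^2h_0$ is bounded for $|\im I|<\ell_*p^{1-\alpha}/2$, a width larger than $\eps^{1/4}$, and $h_0$ is $C\eps$-close to $\tilde h$ in the real $C^2$ norm.
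\end{proof}

\paraga The next lemma follows the scheme of P\"oschel's normal form lemma \cite{Pos93}. We give the proof because we need the remainder to have a type again. From now on, $c_0$ is a sufficiently small stable constant.

\begin{lemma}\label{NF}
Let $H=h+f$ have type $(D,r,\ell,\mu)$, let $\Lambda$ be a submodule of $\Z^n$, and assume that
\begin{gather}
N^{-1/2}\leq\ell\leq c_0,\qquad \eta:=\mu r^{-2}\ell^{-n-1}\leq c_0,\label{S}\\
|k\cdot\nabla h(I)|\geq rN\quad\text{for } I\in D,\ k\in\Z^n\setminus\Lambda,\ |k|\leq N.\label{NR}
\end{gather}
Then there is a symplectic embedding $\Phi:\T^n\times D_{2r/N}\to\T^n\times D_r$, whose image contains $\T^n\times D$ and which moves the actions by at most $C\eta r/N\leq r/(2N)$, such that $H\circ\Phi=h+g+f_+$, where:
\begin{enumerate}
\item[(i)] $g$ has harmonics in $\Lambda$ only. For real $\theta$ and complex $I$ within $10r/N$ of $D$, it is holomorphic in $I$ and $|g|+|\partial_\theta g|+r|\partial_Ig|\leq C\eta r^2$.
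\item[(ii)] $f_+$ has type $\big(D,\,2r/N,\,1/N,\,\eta r^2\exp(-c(\ell N)^{1/\alpha})\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing $H$ by $r^{-2}H(\theta,rI)$, we may assume $r=1$. Let $D^s$ be the complex $s$-neighbourhood of $D$ and $\mathcal W_s=\{|\im\theta|<s\}\times D^s$. We set
\[ \|u\|_s=\sum_k\sup_{D^s}|u_k|\,e^{s|k|},\qquad [u]_s=\|u\|_s+\sum_\partial\|\partial u\|_s, \]
the last sum running over the $2n$ first derivatives. Then $\|\partial u\|_{s-\zeta}\leq\|u\|_s/\zeta$ and $\|\{u,\chi\}\|_s\leq[u]_s[\chi]_s$. Writing $\ad\,u=\{u,\chi\}$ and dividing $\zeta$ into $j$ equal parts, we get
\begin{equation}\label{lie}
\frac1{j!}[\ad^ju]_{s-\zeta}\leq\big(C[\chi]_s/\zeta\big)^j[u]_s .
\end{equation}
For a large stable constant $C_0$, chosen before $c_0$, put
\[ p=\lfloor(\ell N/C_0)^{1/\alpha}\rfloor,\qquad s=\ell p^{1-\alpha}/4,\qquad \zeta=s/(2p). \]
Then $p$ is large, $N\zeta\geq C_0/8$ and $Ns\geq C_0/4$. With $s_i=\ell i^{1-\alpha}$ we have $[f^i]_{s_i/4}\leq C\mu e^{-i}s_i^{-n-1}$. Hence $F_0=\sum_{i\leq p}f^i$ satisfies $[F_0]_s\leq\eta':=C\eta\leq1$. Also $|k\cdot\nabla h|\geq N/2$ on $D^s$ for the vectors $k$ in (\ref{NR}).

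Suppose that after $i<p$ steps $h+F_0$ has become $h+g+F$, where $g$ has harmonics in $\Lambda$ and, for $s'=s-i\zeta$,
\[ [F]_{s'}\leq\eta'e^{-i},\qquad [g]_{s'}\leq\eta'\sum_{0\leq j<i}e^{-j}. \]
Write $F=F_\Lambda+F_\leq+F_>$, according to whether $k\in\Lambda$, or $k\notin\Lambda$ and $|k|\leq N$, or $k\notin\Lambda$ and $|k|>N$. Solve $\{h,\chi\}+F_\leq=0$ harmonic by harmonic. Since the gradient of $k\cdot\nabla h$ is at most $\kappa N$, we have $[\chi]_{s'}\leq C\eta'e^{-i}/N$. The time-one map of $\chi$ moves points by at most this amount, so it sends $\mathcal W_{s'-\zeta}$ into $\mathcal W_{s'}$. It transforms the Hamiltonian into $h+(g+F_\Lambda)+F'$, with
\[ F'=F_>+\sum_{j\geq1}\frac{\ad^j(g+F)}{j!}-\sum_{j\geq1}\frac{\ad^jF_\leq}{(j+1)!}. \]
By (\ref{lie}), $[F']_{s'-\zeta}\leq\eta'e^{-i}\big(e^{-N\zeta}+C/(N\zeta)\big)\leq\eta'e^{-i-1}$ if $C_0$ is large.

After $p$ steps we have $\Phi:\mathcal W_{s/2}\to\mathcal W_s$ with $|\Phi-\mathrm{id}|\leq C\eta/N$, a function $g$ satisfying (i), and a remainder $F_p$ bounded by $\eta'e^{-p}$. Following the flows backwards shows that the image of $\T^n\times D_{1/N}$ contains $\T^n\times D$. It remains to examine
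\[ f_+=F_p+\sum_{i\geq1}f^{p+i}\circ\Phi . \]
On $\mathcal W_{s/4}$ we have $|D\Phi|\leq2$. As $\Phi$ is real on real points, it sends $W(D,2/N,s')$ into $W(D,1,3s')$ for $s'\leq1/N$. Finally, $\ell(p+i)^{1-\alpha}\geq\ell(2pi)^{1-\alpha}\geq3i^{1-\alpha}/N$. So $f^{p+i}\circ\Phi$ is bounded by $\mu e^{-p}e^{-i}$ on $W(D,2/N,i^{1-\alpha}/N)$, and (ii) follows.
\end{proof}

\paraga We now draw two dynamical consequences. In both, $\beta=\exp(-c_*(\ell N)^{1/\alpha})$, where $c_*$ is a small stable constant.

\begin{lemma}\label{drift}
Under the assumptions of Lemma~\ref{NF}, consider a solution with $I(t)\in D$ on an interval $J$ of length at most $1/(r\beta)$. There is a curve $I'(t)$ with $|I'(t)-I(t)|<r$ such that, for $t,t'\in J$ and any real vector $\omega_*\perp\Lambda$,
\begin{gather*}
|h(I'(t'))-h(I'(t))|\leq r^2,\\
|\omega_*\cdot(I'(t')-I'(t))|\leq Cr^2+r\beta\sup_J|\nabla h(I(\cdot))-\omega_*| .
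\end{gather*}
\end{lemma}

\begin{proof}
Let $I'$ be the action in the new coordinates. By (ii) and Cauchy's estimates,
\[ |f_+|+|\partial_\theta f_+|+r|\partial_If_+|\leq C\eta r^2\beta^2\quad\text{on }\T^n\times D_{r/N}, \]
where the powers of $N$ are absorbed because $\ell N\geq N^{1/2}$. Conservation of energy gives the first inequality. The function $G=h-\omega_*\cdot I+g$ commutes with $h+g$, so
\[ |\dot G|=|\{G,f_+\}|\leq(|\nabla h(I)-\omega_*|+Cr)\,r^2\beta^2 . \]
Integrating this gives the second one.
\end{proof}

\begin{lemma}\label{trap}
Let $H$ have type $(D,r,\ell,\mu)$ with $D$ convex, and assume (\ref{S}). Let $v\in\Z^n$, $T>0$ and $\delta\geq r$, with $NT\delta\leq c$ for a small stable constant $c$. Consider a solution with $I(t)\in D$ on an interval $J$ of length at most $1/(r\beta)$. If $|\nabla h(I(t_0))-v/T|\leq\delta$ for some $t_0\in J$, then $|I(t)-I(t_0)|\leq C\delta$ on $J$.
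\end{lemma}

\begin{proof}
Let $C_1$ be large, and let $J'\ni t_0$ be the largest subinterval of $J$ on which $|I(t)-I(t_0)|\leq C_1\delta$. On $I(J')$, if $k\cdot v\neq0$ and $|k|\leq N$, then
\[ |k\cdot\nabla h|\geq1/T-N(1+\kappa C_1)\delta\geq N\delta\geq Nr, \]
provided $c$ is small in terms of $C_1$. So Lemma~\ref{drift} applies with $\Lambda=\Z^n\cap v^\perp$ and $\omega_*=v/T$. For $t\in J'$ and $u=I'(t)-I'(t_0)$, convexity gives
\[ \frac{|u|^2}{2\kappa}\leq r^2+|\nabla h(I'(t_0))\cdot u|\leq CC_1\delta^2+C\delta|u| , \]
with $C$ independent of $C_1$. Thus $|I(t)-I(t_0)|\leq C\sqrt{C_1}\,\delta<C_1\delta$, and $J'=J$.
\end{proof}

\section{Stability}

In this section we prove Theorem~\ref{stab}.

\paraga Let $N_0$ be a large stable integer. The constants $C,c$ will not depend on it. We set
\begin{gather*}
A=4n(n+1),\quad q=2A,\quad B=10q,\qquad N_j=N_0^{\,q^j},\qquad \sigma=N_0^B\sqrt\eps,\\
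r_j=\sigma N_j^{-1},\qquad \sigma_j=\sigma N_j^{-A},\qquad \ell_j=N_j^{-1/2},\qquad \mu_j=\sigma^2N_j^{-B}.
\end{gather*}
Taking $c_1$ large and replacing $\rho$ by $\min(\rho,\rho_0)$, we may assume that $N_0\sigma\leq\rho\leq\rho_0$ and that the Hamiltonian $H_0$ of Lemma~\ref{reduc} has type $(\mathcal B,\sigma,\ell_0,\mu_0)$. The number $K=\K(\sigma^2,\rho)\geq1$ satisfies
\begin{equation}\label{HK}
\sigma K^{n-3}\leq\rho,\qquad\text{and}\qquad \sigma K^{n-2}\leq\rho\ \text{ or }\ \sigma K^{n-1}\leq1 .
\end{equation}
Since $K$ is comparable to $\K(\eps,\rho)$, it is enough to prove the estimate up to the time $\sigma^{-1}\exp(c_*K^{1/\alpha})$.

We argue by contradiction, in positive time; negative times are treated in the same way. So suppose that $|I(t)-I(0)|$ first reaches $\rho$ at a time
\[ t_*\leq\sigma^{-1}\exp(c_*K^{1/\alpha}). \]
Put $J_0=[0,t_*]$ and $\omega^0(t)=\nabla h_0(I(t))$. We shall use Lemmas~\ref{drift} and~\ref{trap} only with $r\leq\sigma$, $\ell=\ell_j$ and $N=KN_j$. Then $\ell N\geq K$, so their condition on the length of the interval holds for $J_0$.

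\paraga Let us first record the traps met by the orbit. For $\omega\in\R^n$ and $\tau>0$, consider the norm
\[ \|x\|_{\omega,\tau}=\min_{T\in\R}\big(|x-T\omega|+\tau|T|\big). \]
Its dual norm is $\max(|k|,|k\cdot\omega|/\tau)$. If $v\in\Z^n\setminus\{0\}$ has norm less than $1$, the minimizing $T$ is not zero, and we may take it positive by changing the sign of $v$. Put $\gamma_j=1/(KN_j^2)$ and
\[ \mathcal V=\{v\in\Z^n\ |\ \|v\|_{\omega^0(t),\sigma}\leq\gamma_0\text{ for some }t\in J_0\}. \]
Let $V$ be the real span of $\mathcal V$ and $\Lambda=\Z^n\cap V^\perp$. We denote by $d$ the rank of $\Lambda$, by $|\Lambda|\geq1$ its covolume, and by $\Pi$ the orthogonal projection onto $V^\perp$.

\begin{lemma}\label{level0}
For all $t\in J_0$ and $v\in\mathcal V$, we have $\|v\|_{\omega^0(t),\sigma}\leq C\gamma_0$. Moreover, $|k\cdot\omega^0(t)|\geq\sigma KN_0$ if $k\in\Z^n\setminus\Lambda$ and $|k|\leq KN_0$.
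\end{lemma}

\begin{proof}
Let $|v-T\omega^0(t_0)|+\sigma T\leq\gamma_0$ with $T>0$. Lemma~\ref{trap} applies with $D=\mathcal B$, $r=\sigma$, $N=KN_0$ and $\delta=\gamma_0/T$. It gives $T|\omega^0(t)-\omega^0(t_0)|\leq C\gamma_0$, hence the first assertion. If $k\notin\Lambda$, then for some $v\in\mathcal V$
\[ 1\leq|k\cdot v|\leq C\gamma_0\max(|k|,|k\cdot\omega^0(t)|/\sigma), \]
and the second assertion follows.
\end{proof}

\paraga We shall reduce the perturbation along shorter and shorter pieces of the orbit. A \emph{chain of length $j$} consists of compact intervals $J_0\supset\dots\supset J_j$, Hamiltonians $H_i=h_i+f_i$, and solutions $z^i=(\theta^i,I^i)$ of $H_i$ on $J_i$, where $z^0$ is the given solution. With $D^{(i)}=I^i(J_i)$ and $\omega^i(t)=\nabla h_i(I^i(t))$, we require that $H_i$ have type $(D^{(i)},r_i,\ell_i,\mu_i)$ and that, for $i<j$:
\begin{itemize}
\item $H_{i+1}=H_i\circ\Phi_i$ and $z^i=\Phi_i(z^{i+1})$ on $J_{i+1}$, where $\Phi_i$ is a symplectic embedding of $\T^n\times D^{(i+1)}_{r_{i+1}}$ into $\T^n\times D^{(i)}_{r_i}$ which moves the actions by at most $\sigma N_i^{-B/2}$;
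\item $|\omega^{i+1}(t)-\omega^i(t)|\leq\sigma N_i^{-B/2}$ on $J_{i+1}$, and $|\nabla^2h_{i+1}-\nabla^2h_i|\leq1/N_i$ on the complex domain of $h_{i+1}$.
\end{itemize}
In particular, $|\omega^j(t)-\omega^i(t)|\leq2\sigma N_i^{-B/2}\leq\sigma$ for $i\leq j$ and $t\in J_j$.

\begin{lemma}\label{extend}
Given a chain of length $j$, let $J_{j+1}\subset J_j$ be a compact interval on which $|k\cdot\omega^j(t)|\geq\sigma_j|k|/10$ for all $k\in\Z^n$ with $0<|k|\leq N_j$. Then the chain extends to length $j+1$ with this interval.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{NF} to $H_j$ with $D=I^j(J_{j+1})$, the zero module, $N=N_j$ and $r=\sigma_j/(10N_j)$. Here $\eta\leq N_j^{-7q}$, and $g$ depends only on $I$. Put $h_{j+1}=h_j+g$ and $f_{j+1}=f_+$.

Since $r_{j+1}\leq r/N_j$, we have $D^{(j+1)}_{r_{j+1}}\subset D_{2r/N_j}$. On the complex domain of $h_{j+1}$, $|\nabla g|\leq C\eta r$ and $|\nabla^2g|\leq C\eta N_j$. This gives the required estimates. The bounds involving $\kappa$ persist because $\sum1/N_i\leq1/\kappa$. Finally $\ell_{j+1}\leq1/N_j$, and $\eta r^2\exp(-cN_j^{1/(2\alpha)})\leq\sigma^2N_j^{-qB}=\mu_{j+1}$ for $N_0$ large.
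\end{proof}

A smaller perturbation makes smaller traps effective. Our orbit moves too far to meet any of them.

\begin{lemma}\label{notrap}
Given a chain of length $j$, let $t\in J_j$ and $v\in\Z^n$. If $\|v\|_{\omega^j(t),\sigma_j}\leq\gamma_j/4$, then $v\in V$.
\end{lemma}

\begin{proof}
Let $|v-T\omega^j(t)|+\sigma_jT\leq\gamma_j/4$ with $T>0$. Put $\delta=\gamma_j/(2T)$ and $\delta_i=\sigma N_i^{-2}$. Then $|\omega^j(t)-v/T|\leq\delta/2$ and $\delta\geq\sigma_j\geq\delta_{j+1}$. Let $i\in\{0,\dots,j\}$ be the smallest index with $\delta_{i+1}\leq\delta$. Since $2\sigma N_i^{-B/2}\leq\delta_{i+1}/2$, we have
\[ |\omega^i(t)-v/T|\leq\delta . \]
If $\delta\geq\sigma$, then $i=0$ and $\|v\|_{\omega^0(t),\sigma}\leq2T\delta\leq\gamma_0$, so $v\in V$.

Suppose that $\delta<\sigma$. We apply Lemma~\ref{trap} to $H_i$ with $r=\delta_{i+1}$ and $N=KN_i$. This is allowed because $\eta=N_i^{4q+(n+1)/2-B}$ and $NT\delta\leq1/N_i$. If $i=0$, we take $D=\mathcal B$ and get $\rho\leq C\sigma$.

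If $i\geq1$, we take $D=\overline B(I^i(t),r_i/2)$. As $\delta<\delta_i=r_i/N_i$, the solution of $H_i$ through $z^i(t)$ cannot reach the boundary of $D$. So it exists and stays in $\T^n\times D$ for all times in $J_0$. Its image under $\Phi_0\circ\dots\circ\Phi_{i-1}$ is the given solution, and again $\rho\leq C\sigma$. In both cases this contradicts $\rho\geq N_0\sigma$.
\end{proof}

\paraga By duality, the absence of traps produces many almost resonant vectors in $\Lambda$. This yields our main inequality.

\begin{lemma}\label{det}
Assume $d\geq1$. Given a chain of length $j$ and $t\in J_j$, let $k_1,\dots,k_p\in\Lambda$, with $0\leq p\leq d$, be independent vectors such that $|k_i\cdot\omega^j(t)|\leq\sigma_j|k_i|$. Then
\[ |\Lambda|\,|\Pi\omega^j(t)|\leq\sigma N_j^{-n-6}\,|k_1|\cdots|k_p|\,K^{d-p}. \]
\end{lemma}

\begin{proof}
Write $\omega=\omega^j(t)$ and $\|\cdot\|=\|\cdot\|_{\omega,\sigma_j}$. Choose a basis $(v_i)$ of $V$ in $\mathcal V$. By Lemma~\ref{level0},
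\[ \|v_i\|\leq\|v_i\|_{\omega,\sigma}\leq2\|v_i\|_{\omega^0(t),\sigma}\leq1/K . \]
Put $Q=N_j^3$ and $Y=KQ^{n+1}$. We claim that every $v\in\Z^n\setminus V$ is at $\|\cdot\|$-distance at least $1/Y$ from $V$. Otherwise $v=x+\sum y_iv_i$ with $\|x\|<1/Y$. Dirichlet's theorem gives integers $1\leq e\leq Q^n$ and $e_i$ with $|ey_i-e_i|\leq1/Q$. The integer vector $ev-\sum e_iv_i$ is not in $V$, and its norm is at most $(n+1)/(KQ)\leq\gamma_j/4$. This contradicts Lemma~\ref{notrap}.

Thus the image of $\Z^n$ in $\R^n/V$ has first minimum at least $1/Y$ for the quotient norm. Its dual lattice is $\Lambda$. By Mahler's inequality, $\Lambda$ contains $d$ independent vectors $l$ with
\[ |l|\leq CY,\qquad |l\cdot\omega|\leq C\sigma_jY . \]
Complete $k_1,\dots,k_p$ to a basis of $V^\perp$ with $d-p$ of them. The determinant of this basis is at least $|\Lambda|$ in absolute value. We may assume $\Pi\omega\neq0$, and we compute the determinant in an orthonormal basis whose first vector is $\Pi\omega/|\Pi\omega|$. This gives
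\[ |\Lambda|\leq C\frac{\sigma_j}{|\Pi\omega|}\,|k_1|\cdots|k_p|\,Y^{d-p}. \]
The lemma follows, since $A-3n(n+1)\geq n+7$.
\end{proof}

\paraga We now use convexity to show that the orbit crosses resonances of $\Lambda$. Put
\[ w=|\Pi\omega^0(0)|,\qquad X=|\Lambda|\,w/\rho . \]
We call a chain of length $j$ \emph{crossing} if there are independent vectors $x_1,x_2\in\Lambda$ of length at most $XN_j$, and a labelling $t_-,t_+$ of the endpoints of $J_j$, such that
\begin{equation}\label{cross}
x_i\cdot\omega^j(t_-)\leq-\sigma_j|x_i|,\qquad x_i\cdot\omega^j(t_+)\geq\sigma_j|x_i|,\qquad i=1,2 .
\end{equation}

\begin{lemma}\label{start}
We have $d\geq2$ and $w\geq c\rho$. For any chain of length $j$, $cw\leq|\Pi\omega^j(t)|\leq Cw$ on $J_j$. The chain of length $0$ is crossing.
\end{lemma}

\begin{proof}
Lemma~\ref{det} with $j=p=0$ gives $|\Pi\omega^0|\leq\sigma K^n$ on $J_0$; this is trivial if $d=0$. By Lemma~\ref{level0}, Lemma~\ref{drift} applies on $J_0$ with $D=I(J_0)$, $r=\sigma$ and $N=KN_0$.

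Take $t,t'\in J_0$ with $|I(t')-I(t)|\geq\rho/2$. Let $u=I'(t')-I'(t)$, so that $\rho/3\leq|u|\leq3\rho$, and let $\omega_*=(\mathrm{Id}-\Pi)\nabla h_0(I'(t))$. Then $|\omega^0-\omega_*|\leq\sigma K^n+C\rho$ on $J_0$. Since $\beta K^n\leq C$, we obtain $|\omega_*\cdot u|\leq C\sigma\rho$. On the other hand, convexity gives
\[ \nabla h_0(I'(t))\cdot u\leq\sigma^2-|u|^2/(2\kappa). \]
Subtracting $\omega_*\cdot u$ and using $\rho\geq N_0\sigma$, we get the first of the inequalities
\begin{equation}\label{sign}
\omega^0(t)\cdot\Pi u\leq-c\rho^2,\qquad \omega^0(t')\cdot\Pi u\geq c\rho^2 .
\end{equation}
The second follows by exchanging $t$ and $t'$.

Every $t$ has such a partner $t'\in\{0,t_*\}$, so $|\Pi\omega^0|\geq c\rho$ on $J_0$. In particular $d\neq0$. Also $d\neq1$, for otherwise (\ref{sign}) would force $\Pi\omega^0$ to vanish at some time. The bounds on $|\Pi\omega^j|$ follow, because $\omega^0$ varies by at most $C\rho$ and $|\omega^j-\omega^0|\leq\sigma$.

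Now take $(t,t')=(0,t_*)$ and $e=\Pi u/|\Pi u|$. Then $e\cdot\omega^0(0)\leq-c\rho$ and $e\cdot\omega^0(t_*)\geq c\rho$. The first minimum of $\Lambda$ is at least $1$, so by Minkowski's inequality the last one is at most $C|\Lambda|$. As $d\geq2$ and $X\geq c|\Lambda|$, for a large constant $C'$ there are two independent vectors $x_1,x_2\in\Lambda$ within $C|\Lambda|$ of $C'Xe$. On $J_0$ they satisfy
\[ |(x_i-C'Xe)\cdot\omega^0|\leq C|\Lambda|w=CX\rho . \]
Hence, for $C'$ large, $|x_i|\leq2C'X$ and (\ref{cross}) holds with $c\rho$ in place of $\sigma_0$. It remains to take $N_0$ large.
\end{proof}

\paraga We come to the inductive step.

\begin{lemma}\label{step}
If there is a crossing chain of length $j$, then $N_j\leq K$, and there is a crossing chain of length $j+1$.
\end{lemma}

\begin{proof}
Lemma~\ref{det} with $p=0$ gives $c\rho\leq\sigma N_j^{-n-6}K^n$, so $N_j\leq K$.

The vectors $x_1+ix_2$, $0\leq i\leq(2N_j+1)^n$, are pairwise non-parallel. So one of them, say $k_2$, is parallel to no non-zero integer vector of length at most $N_j$. We have $|k_2|\leq XN_j^{n+2}$. By (\ref{cross}), $k_2\cdot\omega^j(\tau)=0$ for some $\tau\in J_j$.

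We claim that there are no $t\in J_j$ and $k_1\in\Z^n$, $0<|k_1|\leq N_j$, such that
\begin{equation}\label{double}
|k_1\cdot\omega^j(t)|\leq\sigma_j|k_1|\quad\text{and}\quad|k_2\cdot\omega^j(t)|\leq\sigma_j|k_2| .
\end{equation}
Indeed, we would have $|k_1\cdot\omega^0(t)|\leq2\sigma K$, hence $k_1\in\Lambda$ by Lemma~\ref{level0}. Lemma~\ref{det} with $p=2$ would give
\[ c|\Lambda|w\leq\sigma N_j^{-3}XK^{d-2},\qquad\text{hence}\qquad \rho<\sigma K^{d-2}. \]
By (\ref{HK}), this forces $d=n$ and $\sigma K^{n-1}\leq1$. Then $\Pi$ is the identity, and Lemma~\ref{det} applied to $k_1$ alone gives $m/4\leq|\omega^j(t)|\leq N_j^{-n-5}$. This is false for $N_0$ large, and the claim is proved.

We now distinguish two cases. In the first one, $|k\cdot\omega^j(t)|>\sigma_j|k|/10$ for all $t\in J_j$ and $0<|k|\leq N_j$. We then keep $J_{j+1}=J_j$ and the vectors $x_1,x_2$.

In the second case, let $\tau'\in J_j$ be a time closest to $\tau$ at which $|k_1\cdot\omega^j(\tau')|\leq\sigma_j|k_1|/10$ for some $0<|k_1|\leq N_j$. As above, $k_1\in\Lambda$. Since (\ref{double}) fails at $\tau$ and at $\tau'$, we have $\tau'\neq\tau$ and, after changing the signs of $k_1$ and $k_2$ if necessary,
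\[ k_1\cdot\omega^j(\tau)<-\sigma_j|k_1|,\qquad k_2\cdot\omega^j(\tau')>\sigma_j|k_2| . \]
Let $J_{j+1}$ be the interval with endpoints $t_-=\tau$ and $t_+=\tau'$. Put $Z=\max(|k_1|,|k_2|)$, and let $\tilde k_1,\tilde k_2$ be positive integer multiples of $k_1,k_2$ with lengths in $[Z,2Z]$. The new vectors are
\[ x_1=\tilde k_1+\tilde k_2,\qquad x_2=\tilde k_1+2\tilde k_2 . \]
They are independent, and their lengths are at most $6Z\leq XN_{j+1}$. They satisfy $x_i\cdot\omega^j(t_-)\leq-\sigma_jZ$ and $x_i\cdot\omega^j(t_+)\geq\frac45\sigma_jZ$.

In both cases Lemma~\ref{extend} applies on $J_{j+1}$, and (\ref{cross}) holds for $\omega^j$ with $\sigma_j/10$ in place of $\sigma_j$. Since $\sigma_j/10-\sigma N_j^{-B/2}\geq\sigma_{j+1}$, the extended chain is crossing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stab}]
By Lemmas~\ref{start} and~\ref{step}, there are crossing chains of every length, so $N_j\leq K$ for all $j$. This is absurd. Hence the time $t_*$ does not exist.
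\end{proof}

\section{Instability}

In this section we prove Theorem~\ref{instab}. The constants now depend only on $n,\alpha,L$.

\paraga For $2\leq d\leq n-1$, consider the following variant of Arnold's model, with angles $(x,\varphi)\in\T\times\T^d$ and actions $(y,J)$:
\begin{equation}\label{model}
\tfrac12y^2+\tfrac12|J|^2-U(x,\varphi),\qquad U=1-\cos x+\mu\,g(x)G(\varphi).
\end{equation}
We take
\[ G(\varphi)=\sum_{k\in\Z^d}e^{-\gamma|k|^{1/\alpha}}(1-\cos k\cdot\varphi). \]
Since $|\cos k\cdot\varphi|_{\alpha,L}\leq\exp(C|k|^{1/\alpha})$, the norm of $G$ is finite for a large constant $\gamma$. Let $x_0(t)=4\arctan e^t$ be the separatrix of the pendulum. It solves $\dot x=w(x)$, where $w(x)=2|\sin(x/2)|$.

\begin{lemma}\label{coupling}
There is a function $g$ on $\T$ with finite $(\alpha,L)$-norm and $|g(x)|\leq C(1-\cos x)$, such that $\Gamma(t)=g(x_0(t))$ is even and
\[ \hat\Gamma(\xi):=\int_\R\Gamma(t)\cos(\xi t)\,dt\geq c\exp(-C|\xi|^{1/\alpha}),\qquad\xi\in\R . \]
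\end{lemma}

\begin{proof}
If $\alpha=1$, take $g=1-\cos x$. Then $\hat\Gamma(\xi)=2\pi\xi/\sinh(\pi\xi/2)$.

If $\alpha>1$, choose an even bump function $\psi_0\geq0$, Gevrey of some order less than $\alpha$ and supported in $[-\frac12,\frac12]$. Then $\psi=\psi_0*\psi_0$ satisfies $\hat\psi\geq0$ on $\R$ and $\hat\psi\geq c$ on $[-1,1]$. Define $g$ by
\[ \Gamma(t)=\psi(t)\sum_{j\in\Z}e^{-\gamma'|j|^{1/\alpha}}\cos jt . \]
It vanishes near $x=0$. The lower bound follows from $\hat\Gamma(\xi)=\sum_je^{-\gamma'|j|^{1/\alpha}}\hat\psi(\xi-j)$.

The inverse $t(x)$ of $x_0$ is analytic near $x_0([-1,1])$. On this interval, Cauchy's estimates on discs of radius $\min(c,l/|j|)$ give $|\partial_x^l\cos jt(x)|\leq C^l(l!+|j|^l)$ for $l\geq1$. So the $(\alpha,L)$-norm of $\cos jt(x)$ there is at most $C\exp(C|j|^{1/\alpha})$. The function $\psi(t(x))$ is Gevrey of order less than $\alpha$, so its $(\alpha,L)$-norm is finite. It remains to take $\gamma'$ large.
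\end{proof}

Thus $|U|_{\alpha,L}\leq C$ for $\mu\leq1$, and $U\geq0$ for small $\mu$. We introduce the Melnikov integrals
\[ \mathcal M^\pm(\nu,\varphi)=\int_{\pm t\geq0}\Gamma(t)\,G(\varphi+\nu t)\,dt . \]
They are bounded, and Lipschitz in $\nu$. Their sum $\mathcal M$ satisfies
\begin{equation}\label{mel}
\mathcal M(\nu,\varphi)-\mathcal M(\nu,0)=\sum_ke^{-\gamma|k|^{1/\alpha}}\,\hat\Gamma(k\cdot\nu)\,(1-\cos k\cdot\varphi),
\end{equation}
and all the terms of this series are non-negative.

\paraga Fix $\lambda\geq1$. For $\varphi,\varphi'\in\R^d$, let $S(\varphi,\varphi')$ be the infimum of the action
\[ \int_0^T\big(\tfrac12\dot x^2+\tfrac12|\dot\varphi|^2+U+\tfrac12\lambda^2\big)\,dt \]
over all $T>0$ and all curves in $\R\times\R^d$ from $(-\pi,\varphi)$ to $(\pi,\varphi')$. By Maupertuis' principle, this is the distance for the complete metric $(\lambda^2+2U)(dx^2+d\varphi^2)$. So $S$ is continuous, minimizers exist, and they are solutions of (\ref{model}) with energy $\lambda^2/2$.

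\begin{lemma}\label{action}
Let $\mu$ be small, $T_0=|\varphi'-\varphi|/\lambda\geq1/\mu$ and $\nu=(\varphi'-\varphi)/T_0$. Then, uniformly in $\lambda$,
\[ S(\varphi,\varphi')=8+\lambda|\varphi'-\varphi|+\mu\mathcal M^+(\nu,\varphi)+\mu\mathcal M^-(\nu,\varphi')+O(\mu^{5/4}). \]
Every minimizer has duration $T\leq2T_0$, and its velocity at both ends is $(2,\nu)+O(\mu^{1/4})$.
\end{lemma}

\begin{proof}
Since $1-\cos x=w^2/2$, $\int_{-\pi}^\pi w=8$ and $|\nu|=\lambda$, the action of any admissible curve equals
\[ 8+\lambda|\varphi'-\varphi|+\mathcal E+\mu\int_0^TgG\,dt,\qquad \mathcal E=\frac12\int_0^T\big((\dot x-w(x))^2+|\dot\varphi-\nu|^2\big)dt . \]
For the upper bound, take $T=T_0$ and $\varphi(t)=\varphi+\nu t$. Let $x(t)$ equal $x_0(t)-2\pi$ for $t\leq T_0/2-1$, equal $x_0(t-T_0)$ for $t\geq T_0/2+1$, and be affine in between. This curve has the stated action, with an error $O(e^{-T_0})$.

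Now consider a minimizer. We have $\int(1-\cos x)\,dt\leq8+\mathcal E$, so the upper bound gives $\mathcal E-C\mu(8+\mathcal E)\leq C\mu$, that is, $\mathcal E\leq C\mu$. From $\lambda|T-T_0|\leq\sqrt{2\mathcal ET}$ we get $T_0/2\leq T\leq2T_0$. As $w$ is $1$-Lipschitz, Gronwall's inequality gives
\begin{equation}\label{gron}
|x(t)-x_0(t)+2\pi|+|\varphi(t)-\varphi-\nu t|\leq Ce^t\sqrt{\mu t},
\end{equation}
and there is a symmetric estimate from the other end. The acceleration is bounded, so (\ref{gron}) at $t=\mu^{1/4}$ gives the assertion on the velocities.

Let $\tau=\frac16\log(1/\mu)$. By (\ref{gron}) and $|\Gamma(t)|\leq Ce^{-2|t|}$, the integrals of $gG$ over $[0,\tau]$ and $[T-\tau,T]$ equal $\mathcal M^+(\nu,\varphi)$ and $\mathcal M^-(\nu,\varphi')$, up to $O(\mu^{1/4})$. Also $x(\tau)$ and $x(T-\tau)$ are $O(\mu^{1/6})$, so
\[ \int_\tau^{T-\tau}|gG|\,dt\leq C\int_\tau^{T-\tau}(1-\cos x)\,dt\leq C\Big(\mathcal E+\int_{x(\tau)}^{x(T-\tau)}w\Big)\leq C\mu^{1/3}. \]
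Since $\mathcal E\geq0$, the lower bound follows.
\end{proof}

\paraga We can now follow any path of frequencies along which there are enough almost resonant harmonics.

\begin{proposition}\label{follow}
Let $K\geq1$ and $1\leq\lambda\leq K^d$. Let $\nu:[0,1]\to\R^d$ be a $\lambda$-Lipschitz path with $|\nu|=\lambda$. Assume that for each $s$ there are $d$ independent vectors $k\in\Z^d$ with $|k|\leq K$ and $|k\cdot\nu(s)|\leq K$. Then, for some $\mu\in(0,1]$, the system (\ref{model}) has a solution with
\[ |y(0)|\leq3,\quad|J(0)-\nu(0)|\leq1,\quad|J(T)-\nu(1)|\leq1,\quad 0<T\leq\exp(CK^{1/\alpha}). \]
\end{proposition}

\begin{proof}
Let $|\varphi|=1/K$. By Cramer's rule, one of the $d$ vectors satisfies $cK^{-d}\leq|k\cdot\varphi|\leq1$. So (\ref{mel}) and Lemma~\ref{coupling} give
\[ \mathcal M(\nu(s),\varphi)-\mathcal M(\nu(s),0)\geq\Delta:=\exp(-CK^{1/\alpha}). \]
Take $\mu=\exp(-C_1K^{1/\alpha})$ with $C_1$ large, $N=\lceil\mu^{-2}\rceil$ and $\nu_i=\nu(i/N)$. Choose $m_0,\dots,m_{N+1}\in2\pi\Z^d$ with $|m_{i+1}-m_i-\mu^{-2}\nu_i|\leq C$. We minimize
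\[ \sum_{i=0}^NS(\varphi_i,\varphi_{i+1}) \]
under the constraints $\varphi_0=m_0$, $\varphi_{N+1}=m_{N+1}$ and $|\varphi_i-m_i|\leq1/K$. On this compact set Lemma~\ref{action} applies to every term, with a vector
\[ \tilde\nu_i=\lambda\frac{\varphi_{i+1}-\varphi_i}{|\varphi_{i+1}-\varphi_i|}=\nu_i+O(\mu^2). \]

Suppose that $|\varphi_i-m_i|=1/K$ for some $i$ at a minimum, and replace $\varphi_i$ by $m_i$. The gradient of $\lambda|\varphi_i-\varphi_{i-1}|+\lambda|\varphi_{i+1}-\varphi_i|$ with respect to $\varphi_i$ is $\tilde\nu_{i-1}-\tilde\nu_i=O(\lambda\mu^2)$. In the Melnikov terms, $\tilde\nu_{i-1}$ and $\tilde\nu_i$ may be replaced by $\nu_i$ at a cost $O(\lambda\mu^3)$. Hence the sum decreases by at least
\[ \mu\Delta-C\mu^{5/4}-C\lambda\mu^2, \]
which is positive for $C_1$ large. So the minimum is interior.

Join the points $((2i-1)\pi,\varphi_i)$ by minimizers. The first variation with respect to $\varphi_i$ shows that $\dot\varphi$ is continuous at each junction. All the pieces have the same energy, so $\dot x^2$ is continuous too, and $\dot x>0$ on both sides by Lemma~\ref{action}. The whole curve is therefore a solution. Its duration is at most $C\mu^{-4}$, and Lemma~\ref{action} gives its initial and final velocities.
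\end{proof}

\paraga It remains to find the path. It will move radially away from a periodic frequency, in a badly approximable direction.

\begin{lemma}\label{path}
Let $0<\varrho\leq1$, $\lambda\varrho^d\geq1$ and $K=(\lambda\varrho)^{1/(d-1)}$. Let $e_d=(0,\dots,0,1)$. For some $\mu\in(0,1]$, the system (\ref{model}) has a solution with $|y(0)|\leq3$ and
\[ |J(0)-\lambda e_d|\leq\lambda\varrho+1,\quad|J(T)-J(0)|\geq\lambda\varrho/4-2,\quad 0<T\leq\exp(CK^{1/\alpha}). \]
\end{lemma}

\begin{proof}
Note that $K\varrho\geq1$ and $\lambda\leq K^d$. Let $u\in\R^{d-1}$ be the unit vector proportional to $(2^{i/(d-1)})_{0\leq i\leq d-2}$. The algebraic norm of a non-zero algebraic integer is at least $1$ in absolute value, so $|k'\cdot u|\geq c|k'|^{2-d}$ for $k'\in\Z^{d-1}\setminus\{0\}$. Hence the convex body
\[ \mathcal C=\{\xi\in\R^{d-1}\ |\ |\xi|\leq K,\ |\xi\cdot u|\leq K^{2-d}\} \]
has first minimum at least $c$ with respect to $\Z^{d-1}$. Its volume is at least $c$, so by Minkowski's inequality its last minimum is at most $C$. Define
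\[ \nu(s)=\lambda\frac{(zu,1)}{\sqrt{1+z^2}},\qquad z=\varrho(1+s),\quad s\in[0,1]. \]
There are $d-1$ independent integer vectors $k'$ in $C\mathcal C$, and there is an integer vector $k''$ in $-u/z+C\mathcal C$. The $d$ vectors $(k',0)$ and $(k'',1)$ are independent. Their lengths are at most $CK$, because $1/z\leq K$. Their scalar products with $\nu(s)$ are at most $C\lambda\varrho K^{2-d}=CK$ in absolute value. So Proposition~\ref{follow} applies with $CK$ in place of $K$. Finally, $|\nu(0)-\lambda e_d|\leq\lambda\varrho$ and $|\nu(1)-\nu(0)|\geq\lambda\varrho/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{instab}]
We take $f=-\eps'U$, where $\eps'=c\eps\leq\eps$ is such that $|f|_{\alpha,L}\leq\eps$. We set $x=\theta_1$ and $I_1=\sqrt{\eps'}\,y$, and we use $\sqrt{\eps'}\,t$ as the time of (\ref{model}).

Suppose first that $\rho\geq\eps^{1/(n-1)}$. Take $d=n-1$, $\varphi=(\theta_2,\dots,\theta_n)$ and $(I_2,\dots,I_{n-1},I_n+1)=\sqrt{\eps'}\,J$. Then $h+f$ becomes (\ref{model}). We apply Lemma~\ref{path} with
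\[ \lambda=1/\sqrt{\eps'},\qquad\varrho=16\max\big(\rho,\eps^{\frac1{2(n-1)}}\big), \]
so that $K=(\varrho/\sqrt{\eps'})^{1/(n-2)}\leq C\K(\eps,\rho)$.

Suppose now that $\rho<\eps^{1/(n-1)}$, which implies $n\geq4$. Take $d=n-2$, $\varphi=(\theta_2,\dots,\theta_{n-1})$ and $(I_2,\dots,I_{n-1})=\sqrt{\eps'}\,J$. The action $I_n$ is constant, and we set it to zero. We apply Lemma~\ref{path} with
\[ \lambda=16\rho/\sqrt{\eps'},\qquad\varrho=1, \]
so that $K=\lambda^{1/(n-3)}\leq C\K(\eps,\rho)$.

In both cases $I(0)\in B(0,R/2)$ if $c_4$ is small, and the actions move by at least $4\rho-2\sqrt\eps\geq2\rho$ within a time $C\eps^{-1/2}\exp(C\K(\eps,\rho)^{1/\alpha})$. We stop the solution when it first reaches the distance $2\rho$, so that it stays in $\mathcal D$.
\end{proof}

\end{document}
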